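\documentclass[12pt]{article}

\usepackage{amssymb, amsmath, amsfonts, float}
\usepackage[margin=1in]{geometry}

\newfloat{algorithm}{htbp}{loa}
\floatname{algorithm}{Algorithm}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\argmin}{arg\,min}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\Pn}{\mathbb{P}_n}
\newcommand{\Gn}{\mathbb{G}_n}

\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}

\title{Coverage of percentile intervals when the bootstrap is inconsistent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The percentile bootstrap forms a confidence interval from the quantiles of an estimator recomputed on resampled data. Its usual justification is consistency of the bootstrap distribution, which fails for cube-root estimators such as those of Manski and Grenander. This paper proves that the unmodified percentile interval is nevertheless asymptotically valid for these estimators, with coverage strictly above every nominal level. The method is to study the $p$-value of the true parameter within the bootstrap distribution. In any Gaussian shift experiment, and for any functional however irregular, its normal score is distributed as a contraction of a standard normal variable. Coverage is therefore controlled by median bias alone. We prove a finite-sample counterpart for half-sampling, which applies to an arbitrary statistic of independent data provided no single observation dominates. We also prove that the credible intervals of Chakraborty and Ghosal for monotone regression over-cover at every level, as their simulations suggested.
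\end{abstract}

\section{Introduction}
\label{sec:intro}

Given independent observations $X=(X_1,\ldots,X_n)$, let $T$ be an estimator of a real quantity $\tau_0$. Resampling methods describe the uncertainty in $T$ by recomputing it on perturbed data. Write $T^*$ for the recomputed value, and $\Pr^*$ for probability conditional on $X$. The simplest interval obtained in this way is the percentile interval of Efron (1981), given in Algorithm \ref{alg:perc}.

\begin{algorithm}[ht]
\begin{footnotesize}
\rule{\textwidth}{0.1mm}
\underline{Percentile interval}
\begin{enumerate}
\item Form a resample, by one of two schemes.\\
\emph{Bootstrap:} draw $n$ observations from $X$ with replacement.\\
\emph{Half-sampling:} keep each observation independently with probability $1/2$.
\item Compute the estimate $T^*$ from the resample.
\item Report $C_\alpha=\{t:\ \Pr^*(T^*\le t)\ge\alpha/2 \text{ and } \Pr^*(T^*\ge t)\ge\alpha/2\}$.
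\end{enumerate}
\rule{\textwidth}{0.1mm}
\caption{\small The percentile interval with nominal level $1-\alpha$. We work with the exact resampling distribution throughout.\label{alg:perc}}
\end{footnotesize}
\end{algorithm}

The standard argument for $C_\alpha$ requires the conditional law of $T^*-T$ to approach the sampling law of $T-\tau_0$. For the cube-root estimators of Kim and Pollard (1990) this does not happen. Abrevaya and Huang (2005) showed that the bootstrap is inconsistent for Manski's maximum score estimator, L\'eger and MacGibbon (2006) treated cube-root problems more generally, and Kosorok (2008) and Sen et al.\ (2010) treated the Grenander estimator of a monotone density.

Many replacements have been developed. Subsampling (Delgado et al., 2001) needs a block size, the smoothed bootstrap (Sen et al., 2010) needs a bandwidth, and the reshaped bootstrap of Cattaneo et al.\ (2020) needs an estimate of a Hessian. Likelihood ratio intervals (Banerjee and Wellner, 2001) avoid tuning, but exploit the particular structure of monotone problems. The HulC of Kuchibhotla et al.\ (2024) assumes only a bound on median bias. It takes the range of estimates from disjoint batches of data, and so is wider than the Wald interval in regular problems.

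\subsection{Coverage without consistency}

Two questions are settled here. The first is whether the ordinary percentile interval is valid in cube-root problems. Inconsistency removes the usual proof, but does not decide the matter. The second is Bayesian. Chakraborty and Ghosal (2021) expressed the limiting coverage of a credible interval in monotone regression through a functional of two Brownian motions. Their Monte Carlo tables put this coverage above the credibility level, and Groeneboom and Jongbloed (2023) found the same behaviour for a percentile bootstrap in that model. Does the inequality hold at every level? We know of no earlier proof for either question, and we answer both positively.

Our starting point is the treatment of approximate posteriors by Prangle et al.\ (2013), which builds on Cook et al.\ (2006). They encode coverage at all levels in the distribution of one variable, the $p$-value of the true parameter within the approximation. For resampling this variable is
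\begin{equation}\label{eq:p}
p={\Pr}^*(T^*\le\tau_0),\qquad\text{and}\qquad \alpha/2\le p\le1-\alpha/2\ \Longrightarrow\ \tau_0\in C_\alpha.
\end{equation}
They also point out that an incorrect approximation can have correct coverage. For a diagnostic this is a defect, which they address by truncating to a subset of the data space. For interval estimation it is an opportunity: we can leave the bootstrap distribution uncorrected and analyse $p$ directly. In the problems below $p$ is not uniform, but we show that it is less dispersed than a uniform variable.

Earlier results on $p$ in irregular problems mostly rely on exact uniformity. Hartigan (1969) obtained exact subsample intervals for the centre of a symmetric distribution, and Cavaliere and Georgiev (2020) give conditions under which a bootstrap with a random limit still has uniform $p$-values. Martin (2024) bounds Gaussian posterior probabilities of convex sets by comparison with half-spaces. We assume no convexity. Our analytic tools are the isoperimetric inequality of Bobkov (1997) and the reverse gradient bound of Bakry and Ledoux (1996). The contribution is to derive coverage from them, to extend the argument to general independent data, and to verify the required centring and strictness for cube-root estimators.

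Section \ref{sec:coverage} introduces a contraction property, shows that it yields coverage, and establishes it in Gaussian experiments and for half-sampling. Section \ref{sec:method} applies this to the bootstrap for cube-root estimators. Section \ref{sec:example} treats specific models, and Section \ref{sec:discussion} discusses the scope of the results.

\section{Coverage}
\label{sec:coverage}

Throughout, $Z$ is standard normal, with density $\varphi$ and distribution function $\Phi$. Exact coverage at all levels corresponds to $p\sim\Phi(Z)$. We weaken this as follows.

\paragraph{Definition of contraction property:}
A random variable $p\in[0,1]$ is \emph{contracted} if it has the law of $\Phi(q(Z))$, for some $q:\R\to\R$ such that
\[
0\le q(t')-q(t)\le t'-t\qquad\text{for all }t<t'.
\]
It is \emph{strictly contracted} if the second inequality is always strict. The constants $0$ and $1$ also count as contracted.
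\vspace{4mm}

The property restricts the spread of $p$ but not its location, so some centring is needed. Since $\E p=\Pr(T^*\le\tau_0)$, the quantity $|\E p-1/2|$ measures the median bias of $T^*$. Fix $\alpha\in(0,1)$ and let $z=\Phi^{-1}(1-\alpha/2)$. For $0\le\beta<(1-\alpha)/2$ define
\[
\Gamma(\alpha,\beta)=\Phi(z-\Delta)-\Phi(-z-\Delta),\quad\text{where $\Delta$ solves}\quad \E\Phi(\min\{Z+\Delta,z\})=\tfrac12+\beta.
\]

\begin{result}\label{res:cover}
Let $p$ be contracted.
\begin{enumerate}
\item[(a)] If $p$ and $1-p$ have the same law, then $\Pr(p\le u)=\Pr(p\ge1-u)\le u$ for all $0<u<1/2$. The inequality is strict if $p$ is strictly contracted.
\item[(b)] If $|\E p-1/2|\le\beta$, then $\Pr(\alpha/2<p<1-\alpha/2)\ge\Gamma(\alpha,\beta)$, and some contracted $p$ attains this bound. In particular, $\Gamma(0.05,0)>0.95-10^{-6}$.
\end{enumerate}
\hfill{\rm Proof in Appendix.}
\end{result}

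\subsection{Gaussian experiments}

In many large-sample limits the data contribute one Gaussian process, and resampling adds an independent copy of it. After expansion in an orthonormal basis, these become independent sequences $\xi$ and $\xi'$ of independent $N(0,1)$ variables. The event $T^*\le\tau_0$ becomes an event $\xi+\xi'\in A$, where $A$ is a half-space in regular problems. The same description applies to a flat-prior posterior in a Gaussian shift model.

\begin{result}\label{res:gauss}
For every Borel set $A\subseteq\R^{\mathbb N}$, the variable $p=\Pr(\xi+\xi'\in A\mid\xi)$ is contracted. It is strictly contracted if, for some $k\in\ell^2$, both
\[
A_+=\{x: x\notin A,\ x+k\in A\}\qquad\text{and}\qquad A_-=\{x: x\in A,\ x+k\notin A\}
\]
contain $\xi+\xi'$ with positive probability. Both conclusions persist when the law of $\xi$ is truncated to an event $\{(\xi_1,\ldots,\xi_m)\in B\}$ of positive probability, with $B$ convex.
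\hfill{\rm Proof in Appendix.}
\end{result}

The reason is that the two noises have equal size. Averaging over $\xi'$ makes $\Phi^{-1}(p)$ a $1$-Lipschitz function of $\xi$, whatever the shape of $A$. Gaussian isoperimetry then prevents such a function from being more dispersed than a single coordinate. The last statement covers localisation to a ball of linear summary statistics, in the manner of Prangle et al.\ (2013). Localisation can shift $p$, but it preserves contraction.

\subsection{Finite samples}
\label{sec:finite}

For half-sampling no limit experiment is needed. Let $X_1,\ldots,X_n$ be independent, with any distributions on any measurable spaces. For each $S\subseteq\{1,\ldots,n\}$, let $T_S$ be any real measurable function of $(X_i)_{i\in S}$. Take $T^*=T_S$ with $S$ uniformly distributed, and define
\[
p_{(i)}={\Pr}^*(T_S\le\tau_0\mid i\notin S),\qquad \delta=\max_i|p-p_{(i)}|.
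\]
Thus $\delta$ is the largest change in $p$ caused by deleting one observation.

\begin{result}\label{res:half}
Along any sequence of such problems with $\E\delta\to0$, every limit in distribution of $p$ is contracted. Consequently, for each $\alpha$, $\beta$ and $\varepsilon>0$ there is $\delta_0>0$, depending on nothing else, such that
\[
|\Pr(T_S\le\tau_0)-\tfrac12|\le\beta\quad\text{and}\quad\E\delta\le\delta_0
\qquad\Longrightarrow\qquad
\Pr(\tau_0\in C_\alpha)\ge\Gamma(\alpha,\beta)-\varepsilon.
\]
\hfill{\rm Proof in Appendix.}
\end{result}

No rate of convergence, limit law, smoothness or bound on dimension is assumed. For example, let $T_S$ be any function of the cell counts of a contingency table. Observations in the same cell share a value of $p-p_{(i)}$, and the proof shows that $\sum_i(p-p_{(i)})^2\le1/4$. Hence $\delta\le(4N_{\min})^{-1/2}$, where $N_{\min}$ is the smallest non-zero count, regardless of the statistic and the number of cells.

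This robustness costs nothing to first order in regular problems. If $T$ is asymptotically linear with influence function $\phi$, then $T_S-T=n^{-1}\sum_i\epsilon_i\phi(X_i)+o_P(n^{-1/2})$ with independent random signs $\epsilon_i$. So $C_\alpha$, unlike the HulC, is asymptotically the Wald interval.

The condition on $\delta$, which the HulC does not need, cannot be dropped. Let $X_i\sim U(0,\tau_0)$ and $T_S=\max_{i\in S}X_i/(1-2\log2/n)$, with $T_\emptyset=0$. Then $p=2^{-N}$, where $N\sim\text{Binomial}(n,2\log2/n)$, and so $\E p\to1/2$. However, the interval misses $\tau_0$ when $N=0$, and this event has limiting probability $1/4$.

\section{Method}
\label{sec:method}

We now turn to the ordinary bootstrap for cube-root estimators. We identify the limit of $p$, show that it is symmetric and strictly contracted, and apply Result \ref{res:cover}.

\subsection{Estimators}

Let the $X_i$ have common law $P$, and write $Pf=\int f\,dP$. Let $\Pn$ and $\Pn^*$ be the empirical measures of the data and of a bootstrap resample. Consider criterion functions $m_\theta$, for $\theta\in\Theta\subseteq\R^d$, normalised so that $m_{\theta_0}=0$ at an interior point $\theta_0$. We use the following conditions of Kim--Pollard type, where $C$ denotes a constant.

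\begin{enumerate}
\item[(A1)] The class $\{m_\theta\}$ is VC-subgraph, and $F_r=\sup_{|\theta-\theta_0|\le r}|m_\theta|$ satisfies $P(F_r^2+F_r^4)\le C\min\{r,1\}$ for all $r>0$.
\item[(A2)] For all $r>0$, $\sup_{|\theta-\theta_0|\ge r}Pm_\theta<0$. Also $Pm_{\theta_0+h}=-\frac12h^\top Vh+o(|h|^2)$, with $V$ positive definite.
\item[(A3)] Near $\theta_0$, $P(m_\theta-m_{\theta'})^2\le C|\theta-\theta'|$. For all $g,h\in\R^d$,
\[
\lim_{r\downarrow0}r^{-1}P(m_{\theta_0+rg}-m_{\theta_0+rh})^2=L(g-h),
\]
where $L(h)>0$ for $h\ne0$.
\end{enumerate}

Let $\theta^*$ maximise $\Pn^*m_\theta$ to within $o_P(n^{-2/3})$. For a fixed $c\ne0$ in $\R^d$, set $\tau_0=c^\top\theta_0$ and $T^*=c^\top\theta^*$. Estimators and suprema are assumed measurable, as is customary in empirical process theory.

\subsection{The limiting $p$-value}

By (A3), $L$ is even, conditionally negative definite, homogeneous of degree one and at most $C|h|$. Schoenberg's theorem therefore makes $e^{-L}$ the characteristic function of a symmetric $1$-stable law. The spectral representation of such laws (Samorodnitsky and Taqqu, 1994, Theorem 2.4.3) gives
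\begin{equation}\label{eq:L}
L(h)=\int|u^\top h|\,\mu(du)
\end{equation}
for a finite measure $\mu$ on the unit sphere. Let $W_0,W_1,\ldots$ be independent, continuous, centred Gaussian processes on $\R^d$ with covariance
\[
K(g,h)=\tfrac12\{L(g)+L(h)-L(g-h)\}.
\]
The process $M(h)=W_0(h)+W_1(h)-\frac12h^\top Vh$ almost surely tends to $-\infty$ as $|h|\to\infty$, and has a unique maximiser $\hat h$ (Kim and Pollard, 1990, Lemmas 2.5 and 2.6).

\begin{result}\label{res:limit}
Let $L$ have the form \eqref{eq:L} and be positive away from $0$, and let $V$ be positive definite. Then $\Pr(c^\top\hat h=0)=0$, and
\[
p_\infty=\Pr(c^\top\hat h\le0\mid W_0)
\]
is strictly contracted and has the same law as $1-p_\infty$.
\hfill{\rm Proof in Appendix.}
\end{result}

\subsection{Percentile intervals}

The following is our answer to the first question of Section \ref{sec:intro}.

\begin{result}\label{res:main}
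Assume (A1)--(A3). Then ${\Pr}^*(T^*\le\tau_0)$ and ${\Pr}^*(T^*<\tau_0)$ both converge in distribution to $p_\infty$. For every $\alpha\in(0,1)$, the bootstrap percentile interval has length $O_P(n^{-1/3})$ and
\[
\liminf_{n\to\infty}\Pr(\tau_0\in C_\alpha)>1-\alpha.
\]
More precisely, the probability of missing $\tau_0$ on a given side has upper limit strictly below $\alpha/2$.
\hfill{\rm Proof in Appendix.}
\end{result}

The interval thus shrinks at the same rate as the estimation error. Computing it requires no tuning parameter, and no knowledge of that rate, $V$ or $L$.

\section{Analyses}
\label{sec:example}

\subsection{Maximum score estimation}

Suppose we observe a response $Y\in\{-1,1\}$, a scalar covariate $U$ and a covariate vector $D$. With $\zeta=U+D^\top\theta_0$, Manski's estimator corresponds to
\[
m_\theta=Y\{\ind[U+D^\top\theta\ge0]-\ind[\zeta\ge0]\}.
\]
Let $\Theta$ be compact, and let $D$ be bounded with $\E DD^\top$ non-singular. Assume that $\zeta$ has a uniformly bounded conditional density $\rho(\cdot|D)$, which is continuous and positive at $0$. Assume also that $\lambda(\zeta,D)=\E(Y|\zeta,D)$ has the sign of $\zeta$, and has a uniformly bounded $\zeta$-derivative $\dot\lambda$ with $\dot\lambda(0,D)>0$.

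Half-spaces form a VC class and $F_r\le\ind[|\zeta|\le r|D|]$, which gives (A1). Next,
\[
Pm_{\theta_0+h}=\E\int_{-D^\top h}^0\lambda(s,D)\rho(s|D)\,ds
\]
is continuous, and negative for $h\ne0$. Dominated convergence then gives (A2) and (A3), with
\[
V=\E[\dot\lambda(0,D)\rho(0|D)DD^\top],\qquad L(h)=\E[\rho(0|D)\,|D^\top h|].
\]
By Result \ref{res:main}, the percentile interval for each coefficient is asymptotically valid.

\subsection{Monotone functions}

Let $f$ be a non-increasing density on $[0,1]$, with $f'(x_0)<0$ at an interior point $x_0$. The Grenander estimate of $f(x_0)$ is the left slope at $x_0$ of the least concave majorant of the empirical distribution function.

For monotone regression, Chakraborty and Ghosal (2021) place a conjugate prior on step functions and project each posterior draw onto the monotone functions. Under their regularity conditions, which include a non-zero derivative at the point of interest, they prove that the equal-tailed $1-\alpha$ credible interval has limiting coverage
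\begin{equation}\label{eq:CG}
\Pr(\alpha/2\le Z_B\le1-\alpha/2),\qquad Z_B=\Pr\Big(\argmin_t\{B_0(t)+B_1(t)+t^2\}\ge0\,\Big|\,B_0\Big).
\end{equation}
Here $B_0$ and $B_1$ are independent two-sided Brownian motions. Part (b) below answers our second question.

\begin{result}\label{res:mono}
Let $\alpha\in(0,1)$.
\begin{enumerate}
\item[(a)] The bootstrap percentile interval based on the Grenander estimator satisfies $\liminf_n\Pr(f(x_0)\in C_\alpha)>1-\alpha$.
\item[(b)] The limiting coverage \eqref{eq:CG} is strictly greater than $1-\alpha$.
\end{enumerate}
\hfill{\rm Proof in Appendix.}
\end{result}

\section{Discussion}
\label{sec:discussion}

We have shown that the percentile interval can be justified without consistency of the bootstrap. When the noise is Gaussian in the limit, or when half-sampling is used and no observation dominates, only median bias can cause appreciable under-coverage. For cube-root estimators a reflection symmetry removes this bias, and the interval is strictly conservative.

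The results have limits. They concern the percentile interval, and say nothing in favour of the ``basic'' interval obtained by reflecting it about $T$. Result \ref{res:main} is asymptotic for a fixed $P$. Result \ref{res:half} is uniform over distributions and statistics, but we have not computed $\delta_0$. Its restriction to half-sampling matters, because a general statistic may ignore multiplicities. For the mean of the distinct values in a normal sample, the bootstrap interval is asymptotically too short by a factor $\sqrt{e-1}$. Finally, median bias can be large, for instance at a boundary of the parameter space, and our bounds then offer no protection.

\section*{Appendix: Proofs}

Let $I(u)=\varphi(\Phi^{-1}(u))$, with $I(0)=I(1)=0$. Then $I''=-1/I$ on $(0,1)$, and $I^2$ is Lipschitz on $[0,1]$. For any random variable $f\in[0,1]$ defined jointly with $Z$, the Neyman--Pearson lemma gives
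\begin{equation}\label{eq:NP}
\E[fZ]\le I(\E f).
\end{equation}
If $0<\E f<1$, equality forces $f=\ind[Z>-\Phi^{-1}(\E f)]$ almost surely. Results \ref{res:gauss} and \ref{res:half} both use the following criterion.

\begin{lemma}\label{lem:crit}
Let $p$ and $R$ be random variables in $[0,1]$. Suppose that, for every $C^2$ function $\psi:[0,1]\to(0,1)$,
\begin{equation}\label{eq:crit}
I(\E\psi(p))\le\E\sqrt{I(\psi(p))^2+R^2\psi'(p)^2I(p)^2}.
\end{equation}
Then $p$ is contracted. If also $0<\E p<1$ and $R<1$ almost surely, it is strictly contracted.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:crit}:}
We may assume $0<\E p<1$. Replacing $\psi$ by $\varepsilon+(1-2\varepsilon)\psi$ and letting $\varepsilon\to0$ extends \eqref{eq:crit} to functions with values in $[0,1]$.

Put $Y=\Phi^{-1}(p)\in[-\infty,\infty]$. For $s\in\R$ and $0<\eta<1/2$, take $\psi(u)=\Phi((s-\Phi^{-1}(u))/\eta)$. With $y=\Phi^{-1}(u)$, its first two derivatives are $O\{(1+|y|)\varphi((s-y)/\eta)/\varphi(y)^2\}$. They vanish at the endpoints, so $\psi$ is $C^2$ on $[0,1]$. Writing $G_\eta(s)=\E\Phi((s-Y)/\eta)\in(0,1)$, inequality \eqref{eq:crit} becomes
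\begin{equation}\label{eq:smooth}
I(G_\eta(s))\le\E\left[\frac1\eta\varphi\Big(\frac{s-Y}{\eta}\Big)\sqrt{\eta^2+R^2}\right]\le\sqrt{1+\eta^2}\;G_\eta'(s).
\end{equation}
So $\Phi^{-1}\circ G_\eta$ has derivative at least $(1+\eta^2)^{-1/2}$. In particular $G_\eta$ increases from $0$ to $1$, and $Y$ is almost surely finite.

The map $q_\eta=G_\eta^{-1}\circ\Phi$ is increasing and $\sqrt{1+\eta^2}$-Lipschitz. Also $q_\eta(Z)$ has the law of $Y$ plus independent $N(0,\eta^2)$ noise, so the medians $q_\eta(0)$ are bounded. By the Arzel\`a--Ascoli theorem, $q_\eta$ converges along a sequence $\eta\to0$ to a non-decreasing $1$-Lipschitz $q$ with $q(Z)\sim Y$. Hence $p$ is contracted.

Now suppose that $q(t')-q(t)=t'-t$ for some $t<t'$. Then $q$ has slope one on $[t,t']$. On the interval $(q(t),q(t'))$, the distribution function $G$ of $Y$ is therefore a translate of $\Phi$, and $Y$ has density $I(G)$ there. Let $\chi\ge0$ be continuous, not identically zero, and compactly supported in this interval. Integrate the first inequality of \eqref{eq:smooth} against $\chi$ and let $\eta\to0$. This gives
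\[
0<\E\chi(Y)=\int\chi(s)I(G(s))\,ds\le\E[\chi(Y)R],
\]
which is impossible if $R<1$ almost surely.

\paragraph{Proof of Result \ref{res:cover}:}
In both parts the constants $0$ and $1$ are excluded, so take $p=\Phi(q(Z))$.

(a) The continuous non-decreasing functions $q(t)$ and $-q(-t)$ map $Z$ to the same law, so they coincide. Hence $q(0)=0$. For $s>0$ it follows that $q(t)\le-s$ implies $t\le-s$, and so $\Pr(p\le\Phi(-s))\le\Phi(-s)$. In the strict case $q(-s)>-s$, and continuity of $q$ makes this inequality strict.

(b) The function $\Lambda(x)=\E\Phi(\min\{Z+x,z\})$ is continuous and increases strictly from $0$ to $1-\alpha/2$. Since $\Lambda(0)=1/2-\alpha^2/8$, the value $\Delta$ is well defined and positive. Let
\[
a=\sup\{t:q(t)\le-z\},\qquad b=\inf\{t:q(t)\ge z\}.
\]
As $\alpha/2<\E p<1-\alpha/2$, we have $a<\infty$ and $b>-\infty$. Moreover $|q|<z$ on $(a,b)$, and $b-a\ge2z$.

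If $b$ is finite then $q(t)\ge\min\{t+z-b,z\}$ for all $t$, so $\Lambda(z-b)\le\E p\le\Lambda(\Delta)$. Thus $b-z\ge-\Delta$ in all cases, and symmetrically $a+z\le\Delta$. Hence some $t_0\in[-\Delta,\Delta]$ satisfies $a+z\le t_0\le b-z$, and
\[
\Pr(|q(Z)|<z)\ge\Pr(|Z-t_0|<z)\ge\Gamma(\alpha,\beta).
\]
Equality holds for $q(t)=\min\{t+\Delta,z\}$.

Finally, let $\alpha=0.05$ and $\beta=0$. On $[0,0.01]$ we have
\[
\Lambda'(x)=(2\sqrt\pi)^{-1}e^{-x^2/4}\Phi(\sqrt2(z-x/2))>1/4,
\]
so $\Delta\le\alpha^2/2=0.00125$. Taylor's theorem and $|\varphi'|\le1/4$ give $\Gamma\ge0.95-\Delta^2/4>0.95-10^{-6}$.

\paragraph{Proof of Result \ref{res:gauss}:}
Let $b_j=\E[\ind_A(\xi+\xi')\xi_j'\mid\xi]$. By Bessel's inequality $b\in\ell^2$. When $b\ne0$, apply \eqref{eq:NP} conditionally on $\xi$, with $Z=\langle b/|b|,\xi'\rangle$. This gives
\begin{equation}\label{eq:grad}
|b|\le I(p),
\end{equation}
which is the gradient bound of Bakry and Ledoux (1996). Put $R=|b|/I(p)$, with $0/0=0$.

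Let $p_n=\E[p\mid\xi_1,\ldots,\xi_n]$. As a function on $\R^n$, this is the convolution of a $[0,1]$-valued function with the standard normal density. It is therefore smooth, with $\partial_jp_n=\E[b_j\mid\xi_1,\ldots,\xi_n]$ for $j\le n$. Hence $|\nabla p_n|\le\E[\,|b|\mid\xi_1,\ldots,\xi_n]$. By martingale convergence this bound tends to $|b|$, and $p_n\to p$, almost surely.

Bobkov (1997) proved that, for locally Lipschitz $g:\R^n\to[0,1]$ and the standard normal law,
\begin{equation}\label{eq:bobkov}
I(\E g)\le\E\sqrt{I(g)^2+|\nabla g|^2}.
\end{equation}
Take $g=\psi(p_n)$ and let $n\to\infty$. Bounded convergence gives \eqref{eq:crit}, so $p$ is contracted. The standard normal law truncated to a convex set is a $1$-Lipschitz image of the untruncated law (Caffarelli, 2000). It therefore also satisfies \eqref{eq:bobkov}, and the same argument with $n\ge m$ gives \eqref{eq:crit} after truncation.

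For strictness, note that a contracted variable with positive mean is almost surely positive. Applying this to $A_+$, $A_-$, $A$ and $A^c$ shows that, for almost every $\xi$,
\[
\Pr(\xi+\xi'\in A_+\mid\xi)>0,\qquad\Pr(\xi+\xi'\in A_-\mid\xi)>0,\qquad0<p<1.
\]
Fix such a $\xi$ and suppose that \eqref{eq:grad} is an equality. By the equality case of \eqref{eq:NP}, there are $v\in\ell^2$ and $s\in\R$ such that $\ind_A(\xi+\xi')=\ind[\langle v,\xi'\rangle>s]$ for almost every $\xi'$. Translation by $k$ preserves null sets, by the Cameron--Martin theorem. Hence also $\ind_A(\xi+\xi'+k)=\ind[\langle v,\xi'\rangle+\langle v,k\rangle>s]$ for almost every $\xi'$. One of $A_+$ and $A_-$ then has conditional probability zero, a contradiction. So $R<1$ almost surely, and Lemma \ref{lem:crit} applies.

\paragraph{Proof of Result \ref{res:half}:}
We find approximate versions of \eqref{eq:grad} and \eqref{eq:bobkov}, and then combine them. The first follows the level-one argument of Khot et al.\ (2007). The second is Bobkov's induction with cubic remainders, a device used for a different inequality by De et al.\ (2013). Write $\E_i$ and $\Var_i$ for the mean and variance over $X_i$ alone.

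\emph{Step 1.} Fix the data. Let $\epsilon_i=1$ if $i\in S$ and $\epsilon_i=-1$ otherwise, and let $f=\ind[T_S\le\tau_0]$. Then $a_i:=p-p_{(i)}=\E^*[f\epsilon_i]$. Bessel's inequality gives $\sigma^2:=\sum_ia_i^2\le1/4$, and so $\sum_i|a_i|^3\le\delta$.

A sum of independent centred variables $\zeta_i$ with total variance $\sigma^2>0$ lies within $L^1$-Wasserstein distance $\sigma^{-2}\sum_i\E|\zeta_i|^3$ of $N(0,\sigma^2)$ (Goldstein, 2010). Hence $\sum_ia_i\epsilon_i$ can be coupled to $\sigma Z$ with mean absolute error at most $\delta$. By \eqref{eq:NP}, $\sigma^2=\E^*[f\sum_ia_i\epsilon_i]\le\sigma I(p)+\delta$. Therefore
\begin{equation}\label{eq:level1}
\sum_ia_i^2\le I(p)^2+2\delta,
\end{equation}
which also holds trivially if $\sigma=0$.

\emph{Step 2.} We claim that if $g=g(X)$ takes values in $[\eta,1-\eta]$, where $\eta>0$, then
\begin{equation}\label{eq:tensor}
I(\E g)\le\E\sqrt{I(g)^2+\textstyle\sum_i\Var_ig}+C_\eta\sum_i\E|g-\E_ig|^3,
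\end{equation}
where $C_\eta=\frac16\max_{[\eta,1-\eta]}|I'''|$.

For $n=1$, put $v=\Var g$, $\iota=I(\E g)$ and $e=C_\eta\E|g-\E g|^3$. Taylor's theorem gives $|\E I(g)-(\iota-v/(2\iota))|\le e$. The function $x\mapsto\sqrt{x^2+v}$ is convex and $1$-Lipschitz, so
\[
\E\sqrt{I(g)^2+v}\ge\sqrt{(\iota-v/(2\iota))^2+v}-e\ge\iota-e.
\]
For general $n$, apply the induction hypothesis to $\bar g=\E_ng$. The case $n=1$, Minkowski's inequality and Jensen's inequality give, for $i<n$,
\begin{gather*}
I(\bar g)\le\E_n\sqrt{I(g)^2+\Var_ng}+C_\eta\E_n|g-\E_ng|^3,\\
\sqrt{\Var_i\bar g}\le\E_n\sqrt{\Var_ig},\qquad\E|\bar g-\E_i\bar g|^3\le\E|g-\E_ig|^3.
\end{gather*}
By the first two bounds and convexity of the Euclidean norm,
\[
\sqrt{I(\bar g)^2+\textstyle\sum_{i<n}\Var_i\bar g}\le\E_n\sqrt{I(g)^2+\textstyle\sum_{i\le n}\Var_ig}+C_\eta\E_n|g-\E_ng|^3.
\]
Together with the third bound this proves \eqref{eq:tensor}.

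\emph{Step 3.} Fix a $C^2$ function $\psi:[0,1]\to(0,1)$, and let $C$ denote constants depending only on $\psi$. The function $w=\{I(\psi)^2+\psi'^2I^2\}^{1/2}$ is Lipschitz and bounded away from zero, so $\omega=1/w$ is bounded and Lipschitz. Put $g=\psi(p)$ and $D_i=g-\psi(p_{(i)})$. Then
\[
|D_i|\le C|a_i|,\qquad D_i^2\le\psi'(p)^2a_i^2+C|a_i|^3.
\]
Because $p_{(i)}$ does not depend on $X_i$, we also have
\[
\Var_ig\le\E_iD_i^2,\qquad\E|g-\E_ig|^3\le8\E|D_i|^3,\qquad|\E_i\omega(p)-\omega(p)|\le C(|a_i|+\E_i|a_i|).
\]
H\"older's inequality gives $\E[a_i^2\E_i|a_i|]\le\E|a_i|^3$. Hence
\[
\E[\omega(p)\Var_ig]\le\E[D_i^2\,\E_i\omega(p)]\le\E[\omega(p)\psi'(p)^2a_i^2]+C\E|a_i|^3.
\]
Sum over $i$, and use \eqref{eq:level1} and $\sum_i|a_i|^3\le\delta$, to obtain
\[
\E\Big[\omega(p)\Big\{I(g)^2+\sum_i\Var_ig\Big\}\Big]\le\E w(p)+C\E\delta.
\]
Now apply $\sqrt x\le\{w(p)+x\,\omega(p)\}/2$ in \eqref{eq:tensor}. The outcome is
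\[
I(\E\psi(p))\le\E w(p)+C\E\delta.
\]

\emph{Step 4.} The functions $\psi$ and $w$ are bounded and continuous. If $\E\delta\to0$, every limit in distribution of $p$ therefore satisfies \eqref{eq:crit} with $R=1$, and is contracted.

If no suitable $\delta_0$ existed, there would be a sequence of problems with $\E\delta\to0$, $|\E p-1/2|\le\beta$ and coverage below $\Gamma(\alpha,\beta)-\varepsilon$. Pass to a subsequence along which $p$ converges in distribution. Result \ref{res:cover}(b) applies to the limit. By \eqref{eq:p} and the portmanteau theorem for the open interval $(\alpha/2,1-\alpha/2)$, the lower limit of the coverage is at least $\Gamma(\alpha,\beta)$. This is a contradiction.

\paragraph{Proof of Result \ref{res:limit}:}
Define
\[
e_h(u,s)=\ind[0<s<u^\top h]-\ind[u^\top h<s<0],
\]
as an element of $\mathcal H=L^2(\mu(du)\,ds)$. By \eqref{eq:L}, $\langle e_g,e_h\rangle=K(g,h)$. We may therefore take $W_j(h)$ to be the integral of $e_h$ against a white noise, with independent noises for different $j$. The coordinates of the first two noises in an orthonormal basis of $\mathcal H$ are sequences $\xi$ and $\xi'$, so $p_\infty$ has the form in Result \ref{res:gauss}.

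Translation by $k\in\mathcal H$ adds the function $h\mapsto\langle k,e_h\rangle$ to $M$, and changes the law of $M$ to an equivalent one. We use two such functions.
\begin{enumerate}
\item[(i)] The choice $k=(v^\top u)\ind[|s|\le N]$ gives $v^\top\{\int uu^\top\mu(du)\}h$ on the ball $|h|\le N$. The matrix is invertible because $L$ is positive away from $0$. So every linear function on the ball arises in this way.
\item[(ii)] The choice $k=\text{sign}(s)\ind[|s|\le1]$ gives $\kappa(h)=\int\min\{|u^\top h|,1\}\mu(du)$. This function is even, and bounded away from zero outside each neighbourhood of $0$.
\end{enumerate}

\emph{No atom.} This step adapts an argument of Cattaneo et al.\ (2025). Let
\[
M_y(h)=W_0(h)+W_1(h)-\tfrac12(h-y)^\top V(h-y).
\]
The $W_j$ have stationary increments, so the maximiser of $M_y$ is distributed as $y+\hat h$. Suppose that $\Pr(c^\top\hat h=0,\ |\hat h|<N-1)>0$ for some $N$. For each $|y|\le1$ there is then positive probability that $M_y$ has a unique maximiser over $|h|\le N$, and that it satisfies $c^\top h=c^\top y$. Since $M_y-M$ is affine, (i) shows that the same holds for $M$. As $c^\top y$ varies, this produces uncountably many disjoint events of positive probability, which is impossible.

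\emph{Symmetry.} We have $K(-g,-h)=K(g,h)$. Replacing each $W_j(h)$ by $W_j(-h)$ therefore preserves the joint law, and it changes $\hat h$ to $-\hat h$. As there is no atom, it changes $p_\infty$ to $1-p_\infty$.

\emph{Strictness.} For $t=1,2,\ldots$, equivalence of laws shows that $M-t\kappa$ almost surely has a unique maximiser $\hat h_t$, with $c^\top\hat h_t\ne0$. Since $\kappa$ is even, reflection gives
\[
\Pr(c^\top\hat h<0<c^\top\hat h_t)=\Pr(c^\top\hat h_t<0<c^\top\hat h).
\]
By Result \ref{res:gauss}, it is enough that this probability be positive for some $t$. Suppose not. Then almost surely $c^\top\hat h_t$ has the same sign as $c^\top\hat h$ for all $t$.

Comparison with $h=0$ gives $t\kappa(\hat h_t)\le\max M$, so $\hat h_t\to0$. For any $\varepsilon>0$, $\hat h_t$ is thus eventually the maximiser of $M-t\kappa$ over $|h|\le\varepsilon$. The sign of $c^\top\hat h$ is therefore determined by the white noises on $|s|\le\varepsilon$, for every $\varepsilon$. The noises on the sets $2^{-j-1}<|s|\le2^{-j}$ are independent, so Kolmogorov's zero--one law makes this sign almost surely constant. But by symmetry each sign has probability $1/2$.

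\paragraph{Proof of Result \ref{res:main}:}
The limit of a single bootstrap replicate was identified by Abrevaya and Huang (2005) and L\'eger and MacGibbon (2006). We need several replicates jointly, so we give the argument.

Call a class with envelope $F$ \emph{polynomial} if, for every law $Q$ and $0<\varepsilon<1$, it can be covered by $(a/\varepsilon)^v$ balls in $L^2(Q)$ of radius $\varepsilon(QF^2)^{1/2}$. Subclasses of a VC-subgraph class are polynomial with common constants $a,v$. So are their classes of pairwise products, with envelope $F^2$. We use two facts from van der Vaart and Wellner (1996).
\begin{enumerate}
\item[(E1)] (Theorem 2.14.1.) For a sample from $Q$, the expected supremum norm of the empirical process over a polynomial class is at most $C(a,v)(QF^2)^{1/2}$.
\item[(E2)] (A case of Theorem 2.11.1.) Let $\{f_{n,h}:|h|\le N\}$ be polynomial with fixed constants and envelopes $H_n$. Suppose that $Q_nH_n^2=O(1)$, that $Q_nH_n^4=o(n)$, that the $Q_n$-covariances converge to $K$, and that $\sup_{|g-h|\le\eta_n}Q_n(f_{n,g}-f_{n,h})^2\to0$ whenever $\eta_n\to0$. Then the empirical process of $n$ draws from $Q_n$ converges weakly, in the uniform norm, to the centred Gaussian process with covariance $K$.
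\end{enumerate}

\emph{Rate.} Apply (E1) with $Q=P$, and conditionally with $Q=\Pn$. By (A1) and Jensen's inequality,
\[
\E\sup_{|\theta-\theta_0|\le r}|(\Pn^*-P)m_\theta|\le C\sqrt{\min\{r,1\}/n}.
\]
Letting $r\to\infty$ and using (A2) shows that $\theta^*\to\theta_0$ in probability. With the quadratic decay in (A2), the rate theorem (van der Vaart and Wellner, 1996, Theorem 3.2.5) then gives $h_n^*:=n^{1/3}(\theta^*-\theta_0)=O_P(1)$. Markov's inequality gives
\[
\Pr\{{\Pr}^*(|h_n^*|>N)\ge\alpha/2\}\le(2/\alpha)\Pr(|h_n^*|>N),
\]
which proves the claim about length.

\emph{Joint limit.} Fix $N$, and put $f_{n,h}=n^{1/6}m_{\theta_0+n^{-1/3}h}$ and $H_n=n^{1/6}F_{Nn^{-1/3}}$. By (A1)--(A3), for $|g|,|h|\le N$ and large $n$,
\begin{gather*}
PH_n^2=O(1),\qquad PH_n^4=O(n^{1/3}),\qquad Pf_{n,h}\to0,\\
Pf_{n,g}f_{n,h}\to K(g,h),\qquad P(f_{n,g}-f_{n,h})^2\le C|g-h|.
\end{gather*}
So (E2) applies with $Q_n=P$. By (E1) and the inequalities of Chebyshev and Markov, each of
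\[
\sup_h|(\Pn-P)f_{n,h}|,\qquad\sup_{g,h}|(\Pn-P)f_{n,g}f_{n,h}|,\qquad|(\Pn-P)H_n^2|,\qquad n^{-1}\Pn H_n^4
\]
is $O_P(n^{-1/3})$. Every subsequence therefore has a further subsequence along which (E2) almost surely applies with $Q_n=\Pn$.

Take $J$ conditionally independent resamples, with empirical measures $\Pn^{*j}$. Write $\Gn=\sqrt n(\Pn-P)$ and $\Gn^{*j}=\sqrt n(\Pn^{*j}-\Pn)$. The conditional limit law of the $\Gn^{*j}$ does not depend on the data. Hence $(\Gn,\Gn^{*1},\ldots,\Gn^{*J})$, evaluated at $f_{n,h}$, converges weakly to $(W_0,W_1,\ldots,W_J)$. It follows that
\[
n^{2/3}\Pn^{*j}m_{\theta_0+n^{-1/3}h}=\Gn f_{n,h}+\Gn^{*j}f_{n,h}+\sqrt n\,Pf_{n,h}
\]
converges weakly to $W_0(h)+W_j(h)-\frac12h^\top Vh$, jointly in $j$ and uniformly on compact sets. Let $\hat h^j$ be the unique maximiser of this limit. The near-maximisers $h_n^{*j}$ are tight. Applying the argmax theorem (van der Vaart and Wellner, 1996, Theorem 3.2.2) to the sum of the $J$ processes on $\R^{dJ}$ shows that $(h_n^{*j})_{j\le J}$ converges in distribution to $(\hat h^j)_{j\le J}$.

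\emph{Coverage.} Since $\Pr(c^\top\hat h^j=0)=0$ by Result \ref{res:limit},
\[
\E p^J=\Pr(c^\top h_n^{*j}\le0\text{ for all }j\le J)\longrightarrow\Pr(c^\top\hat h^j\le0\text{ for all }j\le J)=\E p_\infty^J.
\]
Moments determine convergence in distribution on $[0,1]$, so $p$ converges to $p_\infty$. The same calculation applies to $\Pr^*(T^*<\tau_0)$.

If $C_\alpha$ lies above $\tau_0$ then $p\le\alpha/2$, and if it lies below $\tau_0$ then $p\ge1-\alpha/2$. By the portmanteau theorem, the upper limits of these probabilities are at most $\Pr(p_\infty\le\alpha/2)$ and $\Pr(p_\infty\ge1-\alpha/2)$. Both are strictly below $\alpha/2$, by Results \ref{res:limit} and \ref{res:cover}(a).

\paragraph{Proof of Result \ref{res:mono}:}
(a) Put $a=f(x_0)$, which is positive because $f'(x_0)<0$. Take $\Theta=[0,1]$, $\theta_0=x_0$ and
\[
m_\theta(x)=\ind[x\le\theta]-\ind[x\le x_0]-a(\theta-x_0).
\]
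This is a VC-subgraph class with $F_r\le\ind[|x-x_0|\le r]+a\min\{r,1\}$. Also $Pm_\theta=\int_{x_0}^\theta(f-a)$ is concave. Conditions (A1)--(A3) hold with $V=-f'(x_0)$ and $L(h)=a|h|$.

Let $\theta^*$ be the smallest maximiser of $\Pn^*m_\theta$. Let $\hat F^*$ be the least concave majorant for the resample, and $\hat f^*$ its left derivative. Then $\theta^*$ also maximises $\hat F^*(\theta)-a\theta$. By concavity, $\theta^*<x_0$ implies $\hat f^*(x_0)\le a$, and $\theta^*>x_0$ implies $\hat f^*(x_0)\ge a$. The interval can therefore miss $a$ only if
\[
{\Pr}^*(\theta^*<x_0)\le\alpha/2\qquad\text{or}\qquad{\Pr}^*(\theta^*\le x_0)\ge1-\alpha/2.
\]
By Results \ref{res:main}, \ref{res:limit} and \ref{res:cover}(a), each event has probability with upper limit strictly below $\alpha/2$.

(b) In Result \ref{res:limit}, take $d=1$, $L(h)=|h|$, $V=2$, $c=-1$ and $W_j=-B_j$. Then $Z_B=p_\infty$, and Result \ref{res:cover}(a) gives the claim.

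\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Abrevaya, J. and Huang, J. (2005). On the bootstrap of the maximum score estimator. \emph{Econometrica} 73, 1175--1204.

Bakry, D. and Ledoux, M. (1996). L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. \emph{Invent. Math.} 123, 259--281.

Banerjee, M. and Wellner, J. A. (2001). Likelihood ratio tests for monotone functions. \emph{Ann. Statist.} 29, 1699--1731.

Bobkov, S. G. (1997). An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. \emph{Ann. Probab.} 25, 206--214.

Caffarelli, L. A. (2000). Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 547--563.

Cattaneo, M. D., Cox, G. F., Jansson, M. and Nagasawa, K. (2025). Continuity of the distribution function of the argmax of a Gaussian process. Preprint.

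Cattaneo, M. D., Jansson, M. and Nagasawa, K. (2020). Bootstrap-based inference for cube root asymptotics. \emph{Econometrica} 88, 2203--2219.

Cavaliere, G. and Georgiev, I. (2020). Inference under random limit bootstrap measures. \emph{Econometrica} 88, 2547--2574.

Chakraborty, M. and Ghosal, S. (2021). Coverage of credible intervals in nonparametric monotone regression. \emph{Ann. Statist.} 49, 1011--1028.

Cook, S. R., Gelman, A. and Rubin, D. B. (2006). Validation of software for Bayesian models using posterior quantiles. \emph{J. Comput. Graph. Statist.} 15, 675--692.

De, A., Mossel, E. and Neeman, J. (2013). Majority is stablest: discrete and SoS. \emph{Proc. 45th ACM Symposium on Theory of Computing}.

Delgado, M. A., Rodr\'iguez-Poo, J. M. and Wolf, M. (2001). Subsampling inference in cube root asymptotics with an application to Manski's maximum score estimator. \emph{Econom. Lett.} 73, 241--250.

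Efron, B. (1981). Nonparametric standard errors and confidence intervals. \emph{Canad. J. Statist.} 9, 139--158.

Goldstein, L. (2010). Bounds on the constant in the mean central limit theorem. \emph{Ann. Probab.} 38, 1672--1689.

Groeneboom, P. and Jongbloed, G. (2023). Credible intervals and bootstrap confidence intervals in monotone regression. Preprint.

Hartigan, J. A. (1969). Using subsample values as typical values. \emph{J. Amer. Statist. Assoc.} 64, 1303--1317.

Khot, S., Kindler, G., Mossel, E. and O'Donnell, R. (2007). Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? \emph{SIAM J. Comput.} 37, 319--357.

Kim, J. and Pollard, D. (1990). Cube root asymptotics. \emph{Ann. Statist.} 18, 191--219.

Kosorok, M. R. (2008). Bootstrapping the Grenander estimator. \emph{IMS Collections} 1, 282--292.

Kuchibhotla, A. K., Balakrishnan, S. and Wasserman, L. (2024). The HulC: confidence regions from convex hulls. \emph{J. R. Stat. Soc. B} 86, 586--622.

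L\'eger, C. and MacGibbon, B. (2006). On the bootstrap in cube root asymptotics. \emph{Canad. J. Statist.} 34, 29--44.

Martin, R. (2024). Which statistical hypotheses are afflicted with false confidence? arXiv:2404.16228.

Prangle, D., Blum, M. G. B., Popovic, G. and Sisson, S. A. (2013). Diagnostic tools for approximate Bayesian computation using the coverage property. arXiv:1301.3166.

Samorodnitsky, G. and Taqqu, M. S. (1994). \emph{Stable Non-Gaussian Random Processes}. Chapman and Hall.

Sen, B., Banerjee, M. and Woodroofe, M. (2010). Inconsistency of bootstrap: the Grenander estimator. \emph{Ann. Statist.} 38, 1953--1977.

van der Vaart, A. W. and Wellner, J. A. (1996). \emph{Weak Convergence and Empirical Processes}. Springer.

\endgroup

\end{document}
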